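\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\mG}{\mathsf{G}}
\newcommand{\Rae}{\R_{\mathrm{an},\exp}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{\textbf{Local limits of random graphs with an excluded planar minor}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a uniform labelled graph from any minor-closed class that excludes a planar graph converges in distribution when it is seen from a uniform vertex. Condensation may occur, so the limit may have vertices of infinite degree. This proves a conjecture of Georgakopoulos and Wagner for all classes of bounded tree-width, with no assumption on their block structure. We also show that every such class obeys a first-order limit law, and that its counting sequence is given asymptotically either by a regularly varying correction to the exponential growth or by Hayman's saddle point formula. The main step is to prove that the relevant generating series are definable in an o-minimal structure near their radius of convergence.
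\end{abstract}

\section{Introduction}

Much is known about how a large random tree looks from a typical vertex. Aldous~\cite{Aldous} found the limit for critical Galton--Watson trees with finite variance. Stufler~\cite{Source} studied simply generated trees with arbitrary weights. In the regime known as type~I the limit has an infinite spine. In the condensation regime a typical vertex has an ancestor of diverging degree, and limits have to be taken in a compact space that admits infinite degrees.

One of the main applications of such results is to random graphs from restricted classes. If membership in a class is determined by the blocks of a graph, then a uniform connected member is a decorated simply generated tree. This gives Benjamini--Schramm limits for subcritical classes~\cite{GW,Treelike}, and more generally whenever that tree has type~I~\cite{Treelike}. Planar graphs~\cite{Planar} and chordal graphs of bounded tree-width~\cite{CS} have been treated by finer decompositions that are specific to these classes.

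A general minor-closed class is not determined by its blocks, and condensation is common. For instance, among the graphs that become forests after deleting one vertex, a typical member has a vertex adjacent to about half of the others. Prompted by such examples, Georgakopoulos and Wagner~\cite{GW} introduced a compact space of rooted graphs with possibly infinite degrees. They conjectured that the uniform $n$-vertex graph from \emph{every} minor-closed class, rooted at a uniform vertex, converges in this space.

We prove this conjecture for labelled graphs from every minor-closed class that excludes a planar graph. These are exactly the minor-closed classes of bounded tree-width. In fact we show that the probability of every first-order property of the graph and finitely many random vertices converges. Logical limit laws were obtained by Heinig, M\"uller, Noy and Taraz~\cite{HMNT} for addable classes, for graphs on a fixed surface and for some further examples.

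The difficulty can be seen from the union of two minor-closed classes, which is again minor-closed. If the two classes have different local limits, then convergence for the union requires the ratio of their counting sequences to converge. Information on growth constants is therefore not enough. Yet even for the graphs of tree-width at most $k$, the general estimates of Baste, Noy and Sau~\cite{BNS} leave an exponential gap. Precise asymptotics for classes that are not determined by their blocks were found in particular cases by Kurauskas and McDiarmid~\cite{KM} and by Bousquet-M\'elou and Weller~\cite{BMW}, and they show a wide range of singular behaviour. We obtain an asymptotic formula for every class of the kind above.

Our approach does not identify the singularities. We show instead that the generating series are definable in the o-minimal structure $\Rae$, so that their ratios cannot oscillate on the real axis. The same series also solve a polynomial differential system with non-negative coefficients. Together these two facts give enough control off the real axis to estimate local averages of the coefficients. Closure under minors then allows us to remove the averaging.

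Several tools come from earlier work. Logical types were combined with generating series for trees by Woods~\cite{Woods}. Our cuts follow the graph canonisation method of Lokshtanov, Pilipczuk, Pilipczuk and Saurabh~\cite{LPPS}, which uses closest minimum cuts, added edges between highly connected vertices, and the decomposition by clique separators~\cite{Leimer}. The analytic part is modelled on Hayman's admissible functions~\cite{Hayman} and on singularity analysis~\cite{FS}. The algorithmic problem of exactly counting labelled graphs of bounded tree-width with a monadic second-order property is treated by Zou, Wang, Chang, Wang and Ku\v{z}elka~\cite{Zou}.

The conjecture remains open for classes that contain all planar graphs, and we do not treat unlabelled graphs. Our proof identifies the limit law through ratios of generating series and does not give an explicit construction of the limit graph.

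\subsection*{Outline}
Section~\ref{sec:notation} fixes notation and Section~\ref{sec:background} provides background. Section~\ref{sec:space} describes the space in which the limits are taken. The results are stated in Section~\ref{sec:results} and proved in Section~\ref{sec:proofs}.

\section{Notation}\label{sec:notation}

Graphs are simple, and finite unless stated otherwise. A \emph{connected set} is a non-empty set of vertices that induces a connected graph. We write $N(U)$ for the set of vertices outside $U$ with a neighbour in $U$. Two vertices are \emph{twins} if they have the same neighbours. The empty set counts as a clique. The letters $c$ and $C$ denote positive constants that may change from line to line.

All generating series are exponential: a structure with labels $1,\dots,n$ has weight $x^n/n!$. We set $D=x\,\frac{d}{dx}$. For a non-zero series $F(x)=\sum_n F_nx^n$ with non-negative coefficients, let $\mathsf N_F=\mathsf N_F(x)$ be a random integer with $\Prob(\mathsf N_F=n)=F_nx^n/F(x)$. Its mean and variance are
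\[
m_F=D\log F \qquad\text{and}\qquad \sigma_F^2=D^2\log F.
\]

\section{Minor-closed classes and their generating series}\label{sec:background}

\subsection{The random graph}

Let $\cA$ be a class of graphs that is closed under isomorphism and minors and does not contain all planar graphs. By theorems of Robertson and Seymour, its members have tree-width at most some constant $k\ge1$~\cite{RS5}, and $\cA$ is characterised by finitely many excluded minors~\cite{RS20}.

Throughout, $\cG$ is either $\cA$ or the class of connected members of $\cA$. We assume that $\cG$ contains arbitrarily large graphs. Then the set $\cG_n$ of its members with vertex set $\{1,\dots,n\}$ is non-empty for all $n\ge1$. We let $\mG_n$ be a uniform element of $\cG_n$, and $v_1,v_2,\dots$ independent uniform vertices of $\mG_n$. The series
\[
\cG(x)=\sum_n|\cG_n|\frac{x^n}{n!}
\]
has radius of convergence $\rho\in(0,\infty]$, see~\cite{NSTW}.

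\subsection{Stable formulas}

Monadic second-order (MSO) formulas may quantify over vertices and sets of vertices. First-order formulas quantify over vertices only. Connectivity and containment of a fixed minor are MSO properties, and hence so is membership in $\cG$.

Consider a graph with $p\ge0$ distinct roots. A \emph{thread} is a component of the subgraph induced by the non-root vertices of degree two. It is a path or a cycle. We call an MSO formula $\varphi(y_1,\dots,y_p)$ \emph{stable} if there is an integer $J$ such that its truth value at the roots never changes when we subdivide an edge of a thread with at least $J$ vertices.

First-order formulas are stable, by the usual Ehrenfeucht--Fra\"iss\'e argument for long paths and cycles~\cite{Libkin}. Connectivity is clearly stable. Containment of a fixed minor with $h$ vertices is stable too. Indeed, given a model of the minor, a thread with more than $h+2$ vertices has an unused vertex or two adjacent vertices in the same branch set, so it can be shortened without losing the minor. Boolean combinations of stable formulas are stable. In particular, membership in $\cG$ is stable.

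\subsection{Definable functions}

The structure $\Rae$ is the real field expanded by the exponential function and all restricted analytic functions. \emph{Definable} always means definable with parameters in this structure. It is o-minimal~\cite{DM}. We use the following consequences~\cite{Dries}, where $I=(x_0,\rho)$ is an interval that may be shortened by increasing $x_0$.
\begin{itemize}
\item[(O1)] A definable function on $I$ is monotone and differentiable, and its derivative is definable. In particular it has a limit in $[-\infty,\infty]$ as $x\uparrow\rho$.
\item[(O2)] A definable subset of $I\times\R^d$ with discrete fibres is a finite union of graphs of continuous definable maps on $I$.
\end{itemize}
By (O1) and l'H\^opital's rule, definable functions $f,g$ satisfy
\begin{equation}\label{eq:hopital}
\lim_{x\uparrow\rho} f/g=\lim_{x\uparrow\rho} Df/Dg
\end{equation}
if $g\to\infty$, or if $f,g\to0$ and $g>0$. We also use a special case of a theorem of Comte, Lion and Rolin~\cite{CLR}.
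\begin{itemize}
\item[(O3)] If $Y\subset\R^d\times\R^2$ is semialgebraic, then the set of $u\in\R^d$ for which the fibre $Y_u$ has finite area is definable, and the area is a definable function on this set.
\end{itemize}

\section{The space of rooted graphs}\label{sec:space}

Let $\mathcal H$ be the set of isomorphism classes of finite connected rooted graphs. The \emph{profile} of a countable rooted graph $(G,v)$ is the set of those elements of $\mathcal H$ that occur as an induced subgraph of $G$ with root $v$. Following Georgakopoulos and Wagner~\cite{GW}, we regard two rooted graphs as close if their profiles contain the same small graphs. That is, we let
\[
\fG\subset\{0,1\}^{\mathcal H}
\]
be the set of all profiles, with the product topology.

Each coordinate is a first-order property of $(G,v)$. The compactness theorem and the L\"owenheim--Skolem theorem therefore show that $\fG$ is closed, and hence compact and metrisable. For example, stars with a growing number of leaves, rooted at a leaf, converge to the infinite star rooted at a leaf.

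\section{The limit theorems}\label{sec:results}

\subsection{The vicinity of a random vertex}

\begin{theorem}\label{te:local}
Let $\cG$ be a minor-closed class that excludes a planar graph, or the class of connected members of such a class, and suppose that $\cG$ contains arbitrarily large graphs. Then $(\mG_n,v_1)$ converges in distribution in $\fG$. Moreover, the empirical measure
\[
\frac1n\sum_{v=1}^n\delta_{(\mG_n,v)}
\]
converges in distribution to a random probability measure on $\fG$.
\end{theorem}

This is a consequence of the following limit law.

\begin{theorem}\label{te:logic}
For $\cG$ as above and every stable MSO formula $\varphi(y_1,\dots,y_p)$ with $p\ge0$, the limit
\[
\lim_{n\to\infty}\Prob\big(\mG_n\models\varphi(v_1,\dots,v_p)\big)
\]
exists. In particular this holds for every first-order formula.
\end{theorem}

Having a given ball around the root is a first-order property. So $\mG_n$ converges in the Benjamini--Schramm sense whenever $(\mG_n,v_1)$ is tight in the usual local topology. The probability that $\mG_n$ is connected converges as well. Applied to the union of two classes $\cA$ and $\mathcal B$ as in Section~\ref{sec:background}, the theorem shows that $|\cA_n|/|\mathcal B_n|$ has a limit in $[0,\infty]$.

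Stability cannot be dropped in this generality. The class $\cG$ may consist of the paths, and MSO logic can express that a path has an even number of vertices.

\subsection{Asymptotic enumeration}

\begin{theorem}\label{te:count}
For $\cG$ as above, the function $\cG(x)$ is definable on some interval $(x_0,\rho)$, and the following holds.
\begin{enumerate}
\item If $\rho<\infty$ and $\cG(x)=O((\rho-x)^{-a})$ for some $a$, then there are $\beta\in\R$ and a slowly varying function $\mathcal L$ such that
\[
|\cG_n|\sim n!\,\rho^{-n}n^{\beta}\mathcal L(n).
\]
\item In all other cases, with $x_n$ defined by $m_\cG(x_n)=n$,
\[
|\cG_n|\sim n!\,\frac{\cG(x_n)}{\sqrt{2\pi}\,\sigma_\cG(x_n)\,x_n^{\,n}}.
\]
\end{enumerate}
\end{theorem}

\section{Proof of the main results}\label{sec:proofs}

We fix a stable formula $\varphi$ with $p$ free variables and set $K=\max(7k+10,p)$.

\subsection{Preliminaries}

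\subsubsection{Pieces and cuts}

The first lemma is due to Fomin and Villanger~\cite{FV}.

\begin{lemma}\label{le:sets}
Given a connected set $U_0$ in a graph, there are at most $\binom{m+K}{K}$ connected sets $U\supset U_0$ with $|U|=|U_0|+m$ and $|N(U)|\le K$.
\end{lemma}

\begin{proof}
Order the vertices. Starting from $U_0$, take the first unexamined neighbour of the current set, record whether it lies in $U$, and add it if it does. Stop after $m$ positive answers. There are at most $K$ negative answers, and the sequence of answers determines $U$.
\end{proof}

A \emph{piece} is a graph $P$ with an ordered list $\partial P$ of at most $K$ distinct, pairwise non-adjacent \emph{boundary} vertices, such that the remaining \emph{inner} vertices form a connected set $U$ with $N(U)=\partial P$. Only inner vertices carry labels, and $|P|=|U|$. In any graph, a connected set $U$ with $|N(U)|\le K$, together with an order on $N(U)$, defines a \emph{subpiece}. Its edges are those that meet $U$. For subpieces of a piece we require $U$ to consist of inner vertices.

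Let $P$ be a piece of tree-width at most $k$, and let $W_1,W_2\subset\partial P$ be disjoint and non-empty. A \emph{cut} for $(W_1,W_2)$ is a set $X$ of inner vertices such that no component of $P-\partial P-X$ has neighbours in both $W_1$ and $W_2$. Cuts are non-empty. By submodularity of $U\mapsto|N(U)|$, there is a unique cut of minimum size for which the union of the components with a neighbour in $W_1$ is inclusion-minimal. We call it the closest minimum cut.

The pair $(W_1,W_2)$ is \emph{admissible} if it has a cut of size at most $k+1$ and, in case $|\partial P|\ge6k+9$, both $W_1$ and $W_2$ have at least $k+2$ elements. We call $P$ \emph{open} if it has an admissible pair. Then $X(P)$ denotes the closest minimum cut for the first admissible pair, in a fixed order of the pairs of sets of boundary positions. Otherwise $P$ is \emph{closed} and $X(P)=\emptyset$.

\begin{lemma}\label{le:cut}
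Every component of $P-\partial P-X(P)$ has at most $K-1$ neighbours. If $P$ is closed, then any two boundary vertices are joined by $k+2$ internally disjoint paths through inner vertices.
\end{lemma}

\begin{proof}
Suppose that $|\partial P|\ge6k+9$. As $P$ has tree-width at most $k$, it has a separation $(V_1,V_2)$ with $|V_1\cap V_2|\le k+1$ such that both sets $W_i=\partial P\setminus V_i$ have at most $2|\partial P|/3$ elements~\cite{RS2}. Each of them then has at least $|\partial P|/3-(k+1)\ge k+2$ elements, and $(V_1\cap V_2)\setminus\partial P$ is a cut. So $P$ is open, and each component has at most $|\partial P|-(k+2)+(k+1)\le K-1$ neighbours.

If $|\partial P|\le6k+8$, then each component has at most $7k+9$ neighbours. The last claim is Menger's theorem, applied to pairs of singletons.
\end{proof}

\subsubsection{Types and a differential system}

We consider graphs with a list of distinguished vertices and a set of coloured vertices, which is empty unless stated otherwise. The \emph{type} of such a structure is the set of MSO sentences of quantifier rank at most $q$ that it satisfies. In a piece, the boundary vertices are distinguished and uncoloured. The following facts are standard~\cite{CE,Libkin}.
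\begin{itemize}
\item[(T1)] For each number of distinguished vertices there are finitely many types.
\item[(T2)] Replacing a subpiece that has no distinguished inner vertex by a piece of the same type preserves the type of the whole structure.
\item[(T3)] There is an integer $J$ with the following property. If at least $J$ such subpieces have the same ordered boundary and the same type, then attaching one more preserves the type of the whole structure.
\end{itemize}
We choose $q$ so large that the type determines membership in $\cG$, the truth of $\varphi$, whether a structure is a piece, whether it is open, and whether given distinguished vertices form $X(P)$. We require the same for the notions in the proof of Proposition~\ref{pro:definable}, all of which are expressed by MSO formulas that depend only on $k$ and $K$. We enlarge $J$ so that $J\ge\max(5,k+1)$ and so that it witnesses the stability of $\varphi$ and of membership in $\cG$.

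A type is \emph{relevant} if it is the type of a subpiece of a member of $\cG$. Let $f_\tau(x)$ be the generating series of the pieces of relevant type $\tau$. By (T2), all these pieces can be substituted into one fixed member of $\cG$. Hence they have tree-width at most $k$, their subpieces have relevant types, and for some $j$ we have coefficientwise
\begin{equation}\label{eq:dominate}
f_\tau\le\cG^{(j)}.
\end{equation}
In particular $f_\tau$ converges for $|x|<\rho$. Set
\[
E_j(y)=\frac{y^j}{j!}\quad(0\le j<J),\qquad E_J(y)=\sum_{i\ge J}\frac{y^i}{i!}.
\]

\begin{lemma}\label{le:product}
Consider a set of members of $\cG$, or of pieces of one relevant type, in which $r$ distinct labelled vertices are distinguished. Suppose that this set is a union of types, and that after deleting all distinguished vertices, including the boundary, every component has at most $K$ neighbours. Then its generating series is a finite sum of products
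\begin{equation}\label{eq:product}
x^r\prod_{(S,\nu)}E_{j(S,\nu)}(f_\nu(x)),\qquad 0\le j(S,\nu)\le J.
\end{equation}
Here $S$ ranges over the sets of distinguished vertices and $\nu$ over the relevant types with $|S|$ boundary vertices.
\end{lemma}

\begin{proof}
Each component defines a subpiece, whose boundary $S$ inherits the order of the distinguished vertices. Let $j(S,\nu)$ be the minimum of $J$ and the number of components with boundary $S$ and type $\nu$. By (T2) and (T3), these numbers and the graph induced on the distinguished vertices determine the type of the whole structure. The structures with given such data are counted by \eqref{eq:product}.
\end{proof}

We call the series
\[
x,\qquad f_\tau,\qquad e_{j,\tau}=\sum_{i\ge j}f_\tau^{\,i}/i!\qquad(\tau\text{ relevant},\ 0\le j\le J)
\]
the \emph{generators}. Let $\fS$ be the set of polynomials in the generators with non-negative coefficients. Let $B$ be the generating series of members of $\cG$ with $p$ distinct roots, and $A$ the series of those that satisfy $\varphi$. Lemma~\ref{le:product} shows that $\cG,A,B\in\fS$.

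The series $Df_\tau$ counts pieces $P$ of type $\tau$ with a marked inner vertex $v$. Distinguish also the vertices of $X(P)\setminus\{v\}$ in all possible orders, and divide by the number of orders. Lemmas~\ref{le:cut} and~\ref{le:product} give
\begin{equation}\label{eq:ode}
f_\tau'=\text{a non-negative linear combination of products of the form \eqref{eq:product}}.
\end{equation}
Thus $\fS$ is closed under differentiation. The generators solve an autonomous polynomial differential system with non-negative coefficients.

\subsection{Definability}

Solutions of such a system may oscillate, so we need a second set of equations. An open piece has a canonical place at which it can be cut. A closed piece need not have one, as a wheel with its hub as boundary shows. We handle closed pieces by a variant of the dissymmetry formula for trees.

A non-empty vertex set $Y$ of a graph $H$ is \emph{prime} if $Y\setminus Q$ is connected or empty for every clique $Q$. An \emph{atom} is a maximal prime set. Let $\chi(H)=\sum_Q(-1)^{|Q|}$, where $Q$ ranges over all cliques of $H$.

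\begin{lemma}\label{le:euler}
Every connected graph $H$ satisfies
\begin{equation}\label{eq:euler}
1=\sum_{Q\ne\emptyset}(-1)^{|Q|-1}+\sum_Y\sum_{Q\subset Y}(-1)^{|Q|},
\end{equation}
where $Q$ ranges over cliques and $Y$ over the atoms that are not cliques. The number of these atoms is at most the number of non-adjacent pairs of vertices.
\end{lemma}

\begin{proof}
The identity says that $\chi(H)=\sum_Y\chi(H[Y])$. Since $\chi$ vanishes on non-empty complete graphs, both claims hold if $V(H)$ is prime. Otherwise $H=H_1\cup H_2$ for smaller connected induced subgraphs that intersect in a non-empty clique, and $\chi(H)=\chi(H_1)+\chi(H_2)$. A prime set that is not a clique lies in exactly one of $H_1$ and $H_2$, and it is an atom there if and only if it is an atom of $H$. No non-adjacent pair lies in both. The claims follow by induction.
\end{proof}

\begin{proposition}\label{pro:definable}
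All elements of $\fS$ are definable on some interval $(x_0,\rho)$.
\end{proposition}

\begin{proof}
It suffices to treat the vector $f=(f_\tau)_\tau$. Write $u(y)=(E_j(y_\tau))_{1\le j\le J,\,\tau}$. We will express each $f_\tau(x)$ as a definable function of $x$ and $u(f(x))$.

If $\tau$ is open, we distinguish the vertices of $X(P)$. Lemma~\ref{le:product} then shows that $f_\tau$ is $x$ times a polynomial in $x$ and $u(f)$.

\emph{Step 1: closed pieces.} Let $P$ have closed type $\tau$. Form $P^+$ by adding an edge between any two non-adjacent vertices that are joined by $k+2$ internally disjoint paths in $P$. Two such vertices share a bag in every tree-decomposition of $P$ of width at most $k$. So the cliques of $P^+$ have at most $k+1$ vertices. By Lemma~\ref{le:cut}, $\partial P$ is one of them.

Apply \eqref{eq:euler} to the connected graph $H=P^+-\partial P$ and sum over all $P$ of type $\tau$. The left side gives $f_\tau$. In the first sum on the right we distinguish the vertices of $Q$. For atoms with at most $k+1$ vertices we distinguish the vertices of $Y$. By Lemma~\ref{le:product}, these terms contribute $x$ times a real polynomial in $x$ and $u(f)$.

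For an atom with $a\ge k+2$ vertices we sum over all ordered lists of $k+2$ distinct vertices of $Y$, and compensate by the factor
\begin{equation}\label{eq:beta}
\frac1{a(a-1)\cdots(a-k-1)}=\frac1{(k+1)!}\int_0^1s^{a-k-2}(1-s)^{k+1}\,ds.
\end{equation}
We colour $Y$ and distinguish the listed vertices and those of $Q$. Together with the boundary, at most $3k+4\le K$ vertices are now distinguished. We claim:
\begin{itemize}
\item[($*$)] If $U$ is a connected set of undistinguished vertices of $P$ that meets $Y$, then its neighbourhood $S$ in $P$ is not a clique of $P^+$.
\end{itemize}
Otherwise $|S|\le k+1$, so no added edge joins $U$ to a vertex outside $U\cup S$. Hence $U$ is a component of $H-S$. As $Y$ is prime, this gives $Y\subset U\cup S$. The $k+2$ listed vertices would then all lie in $S$, which is impossible.

The neighbourhood of $U$ is a clique of $P^+$ if $U$ defines a closed subpiece, and also if $k+2$ disjoint connected sets have this same neighbourhood. So ($*$) has two consequences. Every subpiece on undistinguished vertices that contains a coloured inner vertex is open. Moreover, at most $k+1$ such subpieces share a given boundary.

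\emph{Step 2: an algebraic system.} Let $N_0=(k+1)2^{K+k+1}$. Consider pieces $P'$ of relevant type in which a non-empty set of inner vertices is then coloured. By induction on the size, call $P'$ \emph{resolvable} if it is open, at most $N_0$ components of $P'-\partial P'-X(P')$ contain coloured vertices, and these components define resolvable pieces for every order of their boundaries.

Only one order is used at each cut, namely the one inherited from the list of distinguished vertices. To count, we therefore define series $z_\gamma(x,s)$, indexed by the types $\gamma$ of coloured pieces, as follows. Given a piece, order $X(P')$ uniformly at random, cut, and repeat independently in all components with coloured vertices, using the inherited orders. The procedure \emph{succeeds} if it meets only open pieces and at most $N_0$ such components at each cut. Let $z_\gamma$ be the generating series of pieces of type $\gamma$, weighted by the probability of success, with $s$ marking coloured vertices. For resolvable pieces this probability is $1$.

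The proof of Lemma~\ref{le:product} now yields a finite system
\begin{equation}\label{eq:algebraic}
z=x\,R(x,s,u,z),\qquad u=u(f(x)),
\end{equation}
where $R$ is a vector of polynomials with non-negative coefficients. It is polynomial in $z$ because of the bound $N_0$. The factor $x$ is there because $X(P')\ne\emptyset$.

Return to the coloured structures from Step~1. Fix $|Q|$ and the coincidences between the ordered vertices of $Q$ and the listed vertices. The resulting set of structures is a union of types. By ($*$) and induction, deleting the distinguished vertices of any of them leaves at most $N_0$ components with coloured vertices, and these are resolvable. Hence the generating series of this set, with $s$ marking the unlisted coloured vertices, is $x$ times a polynomial in $x,s,u,z$ with non-negative coefficients.

Now regard the coordinates of $u$ as independent variables. The system \eqref{eq:algebraic} has a unique formal solution $Z(x,s,u)$, which specialises to $z$. Substituting $Z$ into the polynomial just obtained gives a series $T(x,s,u)$ that is divisible by $x$ and has non-negative coefficients. At non-negative arguments, the sum of $Z$ is the increasing limit of the iterates of \eqref{eq:algebraic} started from $0$. It is therefore the least solution with values in $[0,\infty]$, where $0\cdot\infty=0$. By the Tarski--Seidenberg theorem, $Z$ and $T$ are semialgebraic as $[0,\infty]$-valued functions. So by (O3) the power series
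\[
I(x,u)=\int_0^1T(x,s,u)(1-s)^{k+1}\,ds
\]
is a definable function on the definable set of non-negative arguments where it converges. It converges at $(x,u(f(x)))$ for every $x<\rho$, since a piece $P$ has only polynomially many pairs $(Y,Q)$ in terms of $|P|$.

\emph{Step 3: selecting a branch.} By \eqref{eq:euler} and \eqref{eq:beta}, we have shown that
\[
f(x)=\Phi(x,f(x)),\qquad0\le x<\rho.
\]
Each coordinate of $\Phi(x,y)$ is a real linear combination of a polynomial in $x,u(y)$ and finitely many series $I(x,u(y))$, and all of these are divisible by $x$.

Let $\Omega$ be the set of positive $(x,y)$ such that all these series converge at some point that is strictly larger in every coordinate. It is open and definable, and $\Phi$ is analytic and definable on it. As each $f_\tau$ is strictly increasing, $\Omega$ contains $(x,f(x))$ for $0<x<\rho$. Set
\[
\Gamma=\{(x,y)\in\Omega:\ y=\Phi(x,y),\ \det(\mathrm{Id}-\partial_y\Phi(x,y))\ne0\}.
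\]
The fibres of $\Gamma$ are discrete. By (O2), over some interval $(x_0,\rho)$ it is a finite union of graphs of continuous definable maps. These maps are analytic by the implicit function theorem.

Along the graph of $f$ the determinant is analytic and tends to $1$ as $x\downarrow0$, so it has only countably many zeros. Therefore $f$ agrees with one of the finitely many maps at uncountably many points. By analyticity they agree on all of $(x_0,\rho)$.
\end{proof}

\subsection{Estimates off the real axis}

In this subsection all limits are taken as $x\uparrow\rho$. We introduce the scales
\[
\lambda=\kappa=1/t\ \text{ with }\ t=\log(\rho/x)\quad\text{if }\rho<\infty,\qquad\quad
\lambda=x,\ \ \kappa=1\quad\text{if }\rho=\infty.
\]
In both cases $\kappa=D\log\lambda$. By Proposition~\ref{pro:definable} and \eqref{eq:hopital}, each non-zero $F\in\fS$ has an index
\[
\alpha_F=\lim\frac{\log F}{\log\lambda}=\lim\frac{m_F}{\kappa}\in[0,\infty].
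\]
A series with non-negative coefficients is \emph{tame} if it is $O(\lambda^C)$ for some $C$, and \emph{wild} otherwise. Derivatives of tame series are tame, by convexity. A non-zero $F\in\fS$ is wild exactly when $\alpha_F=\infty$.

Our aim is the following estimate: there are $C,\theta_0>0$ such that for all $x$ close enough to $\rho$,
\begin{equation}\label{eq:decay}
|F(xe^{i\theta})|\le\frac{C\,F(x)}{(1+\sigma_F(x)|\theta|)^2},\qquad|\theta|\le\theta_0.
\end{equation}

\subsubsection{Tame series}

If $\rho=\infty$, tame series are polynomials. For finite $\rho$, the differential system carries the asymptotics from the real axis all the way to the circle of convergence.

\begin{lemma}\label{le:tame}
Let $\rho<\infty$ and let $F\in\fS$ be tame and non-zero. Then
\begin{equation}\label{eq:sector}
F(\rho e^{-tw})/F(\rho e^{-t})\to w^{-\alpha_F}\qquad(t\downarrow0)
\end{equation}
for each real $w>0$, and uniformly for $|w|=1$, $\Re w>0$. If $\alpha_F>0$, then $t\mathsf N_F$ converges in distribution to a $\mathrm{Gamma}(\alpha_F)$ variable, and $t^2\sigma_F^2\to\alpha_F$. If $\alpha_F\ge3$, then \eqref{eq:decay} holds.
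\end{lemma}

\begin{proof}
For real $w$, \eqref{eq:sector} follows by integrating the relation $tm_F\to\alpha_F$.

Let $y_1,\dots,y_d$ consist of $F$ and all tame generators. Each $Dy_i$ is a tame element of $\fS$. As all generators are positive and increasing, only tame generators occur in it. So $Dy_i=\sum_ap_{i,a}y^a$, a finite sum over multi-indices with $p_{i,a}\ge0$. On $\Re w>0$ the functions $Y_i(w)=y_i(\rho e^{-tw})/y_i(\rho e^{-t})$ satisfy
\[
\frac{dY_i}{dw}=-\sum_ac_{i,a}(t)Y^a,\qquad Y_i(1)=1,\qquad c_{i,a}(t)=t\,p_{i,a}\frac{y^a}{y_i}(\rho e^{-t}).
\]
The coefficients $c_{i,a}(t)$ are non-negative and definable, and their sum over $a$ tends to $\alpha_{y_i}<\infty$. Hence each has a finite limit. By the real case of \eqref{eq:sector}, the limiting system is solved by $(w^{-\alpha_{y_i}})_i$, first for real $w$ and then throughout $\Re w>0$ by analyticity. This solution is bounded on the unit half-circle. Gr\"onwall's inequality along the arc from $1$ to $w$ now gives the uniform convergence.

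The Gamma limit follows from \eqref{eq:sector} by Laplace transforms, and $t^2\sigma_F^2\to\alpha_F$ follows from \eqref{eq:hopital}. Finally let $\alpha_F\ge3$ and $r=|t-i\theta|$. The function $s\mapsto s^2F(\rho e^{-s})$ is decreasing near $0$. For small $r$ we obtain
\[
|F(xe^{i\theta})|\le2F(\rho e^{-r})\le2F(x)\,t^2/r^2,
\]
which implies \eqref{eq:decay}.
\end{proof}

\subsubsection{Wild series}

\begin{lemma}\label{le:real}
Let $F\in\fS$ be wild and let $H\in\fS$ be non-zero.
\begin{enumerate}
\item We have $m_F\to\infty$, $m_F\le F^{o(1)}$ and $\sigma_F=o(m_F)$. In particular $\log F'\sim\log F$.
\item We have $\lim\log H/\log F=\lim m_H/m_F=\lim\sigma_H^2/\sigma_F^2$.
\item If $\sigma_F/\kappa\to\infty$, then $(\mathsf N_F-m_F)/\sigma_F$ is asymptotically standard normal.
\end{enumerate}
\end{lemma}

\begin{proof}
A definable $g$ with $g/\kappa\to\infty$ satisfies $D(1/g)\to0$. To see this, use \eqref{eq:hopital} to compare $1/g$ with $t$ if $\rho<\infty$, and with $\log x$ if $\rho=\infty$. Taking $g=m_F$ gives $\sigma_F=o(m_F)$. Comparing $1/\log F$ with $\log\lambda$ gives $m_F=o(\kappa\log^2F)$. This proves the first claim. The second is \eqref{eq:hopital}, applied twice.

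For the third, $D(1/\sigma_F)\to0$ yields $\sigma_F(xe^{h/\sigma_F(x)})\sim\sigma_F(x)$ uniformly for bounded real $h$. By Taylor's formula, the cumulant generating function of $(\mathsf N_F-m_F)/\sigma_F$ tends to $h^2/2$.
\end{proof}

Call $F\in\fS$ \emph{good} if it is wild, $\sigma_F/\kappa\to\infty$, and \eqref{eq:decay} holds.

\begin{lemma}\label{le:closure}
\begin{enumerate}
\item If $F\in\fS$ is wild, $H\in\fS$ is tame or good, and $H=O(F)$, then $|H(xe^{i\theta})|$ is bounded by the right side of \eqref{eq:decay}.
\item Sums and products of tame or good elements of $\fS$ are tame or good.
\item If $f_\tau$ is tame or good, then so is each $e_{j,\tau}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\log H\sim\log F$, then $H$ is good and $\sigma_H\sim\sigma_F$. Otherwise $H\le F^{1-c}$, which suffices because $\sigma_F\le F^{o(1)}$.

(2) Let $H_1\ge H_2$ near $\rho$. If $F=H_1+H_2$ is wild, then $H_1$ is good and $\sigma_F\sim\sigma_{H_1}$, and we apply (1) to both summands. If $F=H_1H_2$ is wild, then $H_1$ is good and $\lim\sigma_{H_1}^2/\sigma_F^2\in[1/2,1]$. We use \eqref{eq:decay} for $H_1$ and the trivial bound for $H_2$.

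(3) Write $f=f_\tau=\sum_nf_nx^n$ and suppose that $F=e_{j,\tau}$ is wild. Then $f/\log\lambda\to\infty$ and $F\sim e^f$, and \eqref{eq:hopital} gives $\sigma_F^2\sim\sigma^2:=D^2f$. The difference $e^f-F$ is $O(f(x)^J)$ on the circle of radius $x$, which is negligible. So we must show that $\sigma/\kappa\to\infty$ and that
\begin{equation}\label{eq:Delta}
\Delta(\theta):=f(x)-\Re f(xe^{i\theta})=\sum_nf_nx^n(1-\cos n\theta)\ge2\log(1+\sigma\theta)-C
\end{equation}
for $0<\theta\le\theta_0$. Any bound $\Delta(\theta)\ge c\sigma^2\theta^2$ implies \eqref{eq:Delta}. There are three cases.

\emph{The series $f$ is good.} Let $m=m_f$. Then $\sigma^2\sim fm^2$, so $\sigma/\kappa\to\infty$. Since $\mathsf N_f/m\to1$ in probability, we have $\Delta(\theta)\ge cfm^2\theta^2$ for $\theta\le1/m$. For $1/m\le\theta\le\theta_0$ choose an integer $\ell\le\theta_0m$ with $\ell\theta\in[\theta_0/2,\theta_0]$. By \eqref{eq:decay} for $f$ we have $\Delta(\ell\theta)\ge f/2$. As $1-\cos\ell y\le\ell^2(1-\cos y)$, it follows that $\Delta(\theta)\ge cf/m^2\ge f^{1/2}$. This suffices because $\log\sigma=O(\log f)$.

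\emph{The series $f$ is tame and $\rho=\infty$.} Then $f$ is a polynomial of degree $d\ge1$, and $\sigma^2$ has order $x^d$. The leading term gives $\Delta(\theta)\ge cx^d\theta^2$ for $\theta\le1/d$.

\emph{The series $f$ is tame and $\rho<\infty$.} Let $h(t)=t\,(Df)(\rho e^{-t})$. This function is regularly varying and tends to infinity as $t\downarrow0$. Choose $\theta_0$ so small that $h$ is decreasing and at least $4$ on $(0,2\theta_0]$. The index $\alpha$ of $Df$ is at least $1$, and $\sigma^2\sim\alpha h(t)/t^2$. So $\sigma/\kappa\to\infty$.

Let $\Lambda=2e^{2\pi}$. For $\theta\le\Lambda t$, the Gamma limit in Lemma~\ref{le:tame} gives
\[
\Delta(\theta)\ge c\,\theta^2\sigma^2\,\Prob\big(\mathsf N_{D^2f}\le1/(\Lambda t)\big)\ge c'\theta^2\sigma^2.
\]
For $\Lambda t\le\theta\le\theta_0$ let $r=|t-i\theta|$. We integrate $(Df)(\rho e^{-\zeta})$ along the real axis from $t$ to $r$, and then along the circular arc from $r$ to $t-i\theta$. By \eqref{eq:sector}, the arc contributes at most $\pi h(r)$ in absolute value if $\theta_0$ is small. Hence
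\begin{align*}
\Delta(\theta)&\ge\int_t^rh(s)\frac{ds}s-\pi h(r)\\
&\ge h(2t)\log2+h(r)\Big(\log\frac r{2t}-\pi\Big)\ge c\,h(t)+2\log\frac r{2t}.
\end{align*}
Since $2\log(1+\sigma\theta)\le\log h(t)+2\log(r/t)+C$, this proves \eqref{eq:Delta}.
\end{proof}

It remains to deal with the recursion in \eqref{eq:ode}. The point is that nesting pieces inside one another cannot by itself produce wild growth.

\begin{proposition}\label{pro:good}
Every element of $\fS$ is tame or good.
\end{proposition}

\begin{proof}
Write $\tau\to\nu$ if $f_\nu$ occurs on the right side of equation \eqref{eq:ode} for $f_\tau'$. We treat the strongly connected components of this digraph in an order in which all arrows leaving a component lead to earlier ones. By Lemma~\ref{le:closure}, it suffices to show that the $f_\tau$ in a component $\cS$ are tame or good, given that all generators of earlier components are.

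If $\tau\to\nu$, then $f_\nu=O(f_\tau')$. So either all $f_\tau$ with $\tau\in\cS$ are tame, and we are done, or all are wild. In the latter case fix $\tau_0\in\cS$ and set $F=f_{\tau_0}$. By Lemma~\ref{le:real},
\begin{equation}\label{eq:logs}
\log f_\tau'\sim\log f_\tau\sim\log F,\qquad\tau\in\cS.
\end{equation}
Hence no product in the equations for $\cS$ contains two factors with types in $\cS$, or a factor $E_j(f_\nu)$ with $\nu\in\cS$ and $j\ge2$. For $f=(f_\tau)_{\tau\in\cS}$ the equations are therefore linear:
\[
f'=Mf+b.
\]
The entries of $M$ and $b$ are non-negative polynomials in $x$ and earlier generators, so they are tame or good.

\emph{Step 1: there is a tame vector $g$ with $g'\ge Mg$ and $g(x)>0$ for $x>0$.} Fix a piece $P_0$ of type $\tau_0$. Let $g_\tau$ count the pieces of type $\tau$ together with an isomorphism from $P_0$ onto a subpiece. It converges for $|x|<\rho$. Repeat the derivation of \eqref{eq:ode} for $g_\tau$, keeping only those terms in which the copy of $P_0$ lies in the unique component with type in $\cS$. This gives $g'\ge Mg$ coefficientwise. Since $g_{\tau_0}\ne0$ and $\cS$ is strongly connected, all $g_\tau$ are non-zero. For the same reason they are all tame if $g_{\tau_0}$ is.

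Write $g_{\tau_0}=x^{|P_0|}\sum_mc_mx^m$, and let $m\ge1$. Take $j$ structures counted by $c_m$, and successively substitute each for the copy of $P_0$ in the next. By (T2) the result is counted by $c_{jm}$. The $j$ structures can be recovered from the result together with the chain of nested subpieces and their boundary orders. Lemma~\ref{le:sets} bounds the number of such chains, and we get
\[
c_m^{\,j}\le\left(K!\binom{m+K}K\right)^{j}c_{jm}.
\]
Taking $j$th roots and letting $j\to\infty$ yields $c_m\le K!\binom{m+K}K\rho^{-m}$, where $\infty^{-m}=0$. So $g_{\tau_0}$ is tame.

\emph{Step 2: the growth of $f$ comes from $b$.} The limits
\[
\Pi_{\tau\nu}=\lim M_{\tau\nu}f_\nu/f_\tau'
\]
form a substochastic matrix. Suppose that it has spectral radius $1$. Then there is a non-empty $\cS'\subset\cS$ with $\sum_{\nu\in\cS'}\Pi_{\tau\nu}=1$ for all $\tau\in\cS'$. Let $y_\tau=f_\tau F^{-1/2}$. By \eqref{eq:logs} and Lemma~\ref{le:real} we have $F'/F\sim f_\tau'/f_\tau$. So near $\rho$,
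\[
y_\tau'=\big(\tfrac12+o(1)\big)F^{-1/2}f_\tau'\le\sum_{\nu\in\cS'}M_{\tau\nu}y_\nu,\qquad\tau\in\cS'.
\]
The comparison principle for linear systems with non-negative coefficients gives $y_\tau=O(g_\tau)$. This is impossible, since $y_\tau=F^{1/2+o(1)}$ and $F$ is wild.

Thus $\Pi$ has spectral radius less than $1$. In particular some row sum is less than $1$, so $b_\tau\ge cf_\tau'$ for some $\tau$. This $b_\tau$ is good and $\sigma_F\sim\sigma_{b_\tau}$, whence $\sigma_F/\kappa\to\infty$. Furthermore there is a vector $\xi\ge\mathbf 1$ with $\xi=\mathbf 1+\Pi\xi$.

\emph{Step 3: the estimate.} Let $w=\sigma_F^{-2}$ and $h_\tau(x)=\theta^2|f_\tau(xe^{i\theta})|$. Apply Lemma~\ref{le:closure}(1) to $b_\tau\le f_\tau'$. For $|\theta|\le\theta_0$ and almost all $x$ near $\rho$ we obtain
\[
h'\le Mh+Cwf'.
\]
On the other hand, let $H_\tau=\xi_\tau wf_\tau$. Since $\log w=o(\log F)$, we have $w'/w=o(f_\tau'/f_\tau)$. Therefore
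\[
H_\tau'-(MH)_\tau=\big(\xi_\tau-(\Pi\xi)_\tau+o(1)\big)wf_\tau'\ge\tfrac12wf_\tau'.
\]
Fix $x_0$ beyond which both inequalities hold. Choose $C'\ge2C$ with $h(x_0)\le C'H(x_0)$ for all $|\theta|\le\theta_0$. The comparison principle gives $h\le C'H$ on $[x_0,\rho)$. Together with $|f_\tau(xe^{i\theta})|\le f_\tau(x)$ and $\sigma_{f_\tau}\sim\sigma_F$, this is \eqref{eq:decay} for $f_\tau$.
\end{proof}

\subsection{Twins and threads}

Estimate \eqref{eq:decay} concerns a short arc only, so it does not exclude periodic behaviour of the coefficients. For that we use closure under minors.

In a member of $\cG$, any $J$ twins have at most $k$ neighbours, because $K_{k+1,k+1}$ has tree-width $k+1$. By (T3) we may add a further twin to them without leaving $\cG$. Call an unrooted graph \emph{$T$-reduced} if all its twin classes and threads have fewer than $T$ vertices.

\begin{lemma}\label{le:reduced}
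For each fixed $T\ge J$, the probability that $\mG_n$ is $T$-reduced is $O(1/n)$.
\end{lemma}

\begin{proof}
Choose $r>T+1$ with the following property: every tree with at least $r$ vertices, at most $2k+2$ of them marked, has $T$ unmarked leaves or a path of $T$ unmarked vertices of degree two. Let $r'\ge Tr$ be a large constant.

Given $G\in\cG_n$, take a rooted tree-decomposition of width at most $k$ in which each node has at most two children. Repeatedly select a lowest node whose subtree contains more than $r'$ vertices not contained in the subtrees of previously selected nodes. Then close the selection under lowest common ancestors. At most $2n/r'$ nodes are selected. The rest of the tree has at most $4n/r'+1$ components, each adjacent to at most two selected nodes.

Delete the bags of the selected nodes from $G$. This removes at most $2(k+1)n/r'$ vertices. Each remaining component has at most $r'$ vertices and at most $2k+2$ neighbours, and at most $4^{k+1}(4n/r'+1)$ different neighbourhoods occur.

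We call each component with at least $r$ vertices a \emph{site}. We group the smaller components, as far as possible, into groups of $T$ with the same neighbourhood, and call the union of each group a site too. If $r'$ and $n$ are large enough, the sites cover at least $n/2$ vertices. So there are at least $n/(2r')$ of them.

For a site $U$ we construct $G'\in\cG_n$ by changing only edges that meet $U$.
\begin{itemize}
\item If $U$ is a group, contract its components to $T$ twins. Then add twins until the number of vertices is restored.
\item If $U$ is a single component, keep a spanning tree of $U$ and one edge to each vertex of $N(U)$. Mark the ends of these edges in $U$. If there is a path of $T$ unmarked vertices of degree two, stop. Otherwise there are $T$ unmarked leaves. Contract the rest of the tree to one vertex, and add twin leaves until the number of vertices is restored.
\end{itemize}
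These operations preserve $N(U)$ and membership in $\cA$, and they keep connected graphs connected. Call a vertex of $G'$ \emph{special} if it lies in a twin class or thread with at least $T$ vertices. By construction $U$ contains a special vertex.

Now suppose that $G$ is $T$-reduced. Vertices outside $U\cup N(U)$ have the same neighbours in $G$ and $G'$. It follows that $G'$ has only $O(1)$ special vertices. In $G'$, the set $U$ either consists of special vertices, or is a connected set of bounded size with at most $2k+2$ neighbours that contains a special vertex. By Lemma~\ref{le:sets}, there are $O(1)$ possibilities for $U$ given $G'$, and then $O(1)$ possibilities for $G$. Counting the pairs $(G,U)$ proves the lemma.
\end{proof}

\begin{lemma}\label{le:smooth}
For every integer $\ell\ge1$ there is a constant $C_\ell$ with the following property. For all $x>0$ and all $n>\ell$, the numbers $a_n=A_nx^n$ and $b_n=B_nx^n$ satisfy
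\[
|a_{n+1}-a_n|\le\frac2\ell\,(b_{n-\ell}+b_{n+\ell})+\frac{C_\ell}n\,(b_n+b_{n+1}).
\]
The same holds with $b$ in place of $a$.
\end{lemma}

\begin{proof}
In a graph with $p$ distinct roots, call a thread or a twin class of non-root vertices \emph{flexible} if it has at least $J$ vertices. Since $J\ge5$, no non-root vertex in or adjacent to a flexible thread has a non-root twin. The neighbours of a flexible twin class have degree at least $5$. Adding a twin does not change the twin relation between existing vertices. Hence the flexible parts are disjoint, and their sizes can be varied independently over $\{J,J+1,\dots\}$ without creating or destroying flexible parts. By (T3) and stability, doing so affects neither membership in $\cG$ nor the truth of $\varphi$.

The \emph{skeleton} of the rooted graph is obtained by replacing each flexible twin class by one vertex, each flexible path by a path with two vertices, and each flexible cycle by an isolated vertex. The three kinds receive different marks, and labels are forgotten. The \emph{excess} of the graph is the sum of $|U|-J$ over its flexible parts $U$.

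Fix a skeleton. Let $\pi(i)$ be the total weight of the labelled rooted graphs with this skeleton and with excess $i$. Counting such graphs together with an isomorphism to the fixed skeleton, we see that $\sum_i\pi(i)(z/x)^i$ is proportional to a product with one factor
\[
\sum_{i\ge0}\frac{z^i}{(i+J)!},\qquad\sum_{i\ge0}z^i,\qquad\text{or}\qquad\sum_{i\ge0}\frac{z^i}{2(i+J)}
\]
for each flexible twin class, path or cycle, respectively. Each factor is proportional to $\sum_i\Ex[V^i]z^i/i!$ for a positive random variable $V$. We may take $V$ to be a $\mathrm{Beta}(1,J)$ variable, a standard exponential variable, or the product of a standard exponential and an independent $\mathrm{Beta}(J,1)$ variable.

If there is at least one flexible part, it follows that $i!\,\pi(i)$ is proportional to $\Ex[(xS)^i]$, where $S$ is a sum of independent variables of these kinds. This sequence is log-convex by the Cauchy--Schwarz inequality. So with $r_i=\pi(i+1)/\pi(i)$, the sequence $(i+1)r_i$ is non-decreasing. Consequently there is an $i_0$, depending only on $\ell$, such that $\pi(i\pm\ell)\ge\frac12r_i^{\pm\ell}\pi(i)$ for $i\ge i_0$. Since $|r-1|\le(r^\ell+r^{-\ell})/\ell$ for all $r>0$, we obtain
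\[
|\pi(i+1)-\pi(i)|\le\frac2\ell\big(\pi(i-\ell)+\pi(i+\ell)\big),\qquad i\ge i_0.
\]
This holds trivially if there are no flexible parts.

Now sum over the skeletons of the graphs counted by $A$, taking for each the value of $i$ that corresponds to $n$ vertices. The terms with $i<i_0$ involve only graphs with $n$ or $n+1$ vertices and excess at most $i_0$. After forgetting the roots, these graphs are $T$-reduced for some $T$ that depends only on $J$, $i_0$ and $p$. By Lemma~\ref{le:reduced} their total weight is at most $C_\ell(b_n+b_{n+1})/n$. The same argument applies to $B$.
\end{proof}

\subsection{The limit theorems}

\begin{proof}[Proof of Theorems~\ref{te:logic} and~\ref{te:count}]
Definability of $\cG(x)$ is part of Proposition~\ref{pro:definable}. We first choose an integer $d\ge0$ such that $\hat B=D^dB$ is either good, or tame with index at least $3$.

If $\cG(x)$ is wild, then so is $B$, and we take $d=0$ by Proposition~\ref{pro:good}. Otherwise $\rho<\infty$, because $\cG(x)$ is not a polynomial. We claim that some derivative of $\cG(x)$ is then unbounded on $(0,\rho)$. If not, \eqref{eq:dominate} shows that all generators are bounded. Being bounded solutions of a polynomial differential system, they continue analytically past $\rho$. So does $\cG(x)$, contrary to Pringsheim's theorem. Hence some $D^jB$ is unbounded. Then $D^{j+1}B$ has index at least $1$, and each further application of $D$ raises the index by $1$. We take $d=j+3$.

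Let $\hat A=D^dA$. By (O1) the limit
\[
L=\lim_{x\uparrow\rho}\hat A(x)/\hat B(x)\in[0,1]
\]
exists. Let $F$ be either $\hat B$ or $\hat A+\hat B$. By Lemmas~\ref{le:tame} and~\ref{le:real} and Proposition~\ref{pro:good}, both choices satisfy \eqref{eq:decay} with a common $\theta_0<\pi$, and $\sigma_F\sim\sigma_{\hat B}\to\infty$. For both, $(\mathsf N_F-m_F)/\sigma_F$ converges to the same normal or standardised Gamma law. Let $c_0>0$ be its density at $0$. As $\log(F/\hat B)$ is bounded, \eqref{eq:hopital} gives
\[
m_F-m_{\hat B}=o(\kappa)=o(\sigma_{\hat B}).
\]
For large $n$ define $x_n$ by $m_{\hat B}(x_n)=n$, so that $x_n\uparrow\rho$, and set
\[
h_n=c_0\,\hat B(x_n)/\sigma_{\hat B}(x_n).
\]

Let $(\omega_j)_{j\in\mathbb Z}$ be the Fourier coefficients of $(1-|\theta|/\theta_0)_+$. They are non-negative and sum to $1$, and $\omega_0>0$. For every integer $N$,
\begin{equation}\label{eq:fejer}
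\sum_j\omega_jF_{N+j}x_n^{N+j}=\frac1{2\pi}\int_{-\theta_0}^{\theta_0}\Big(1-\frac{|\theta|}{\theta_0}\Big)F(x_ne^{i\theta})e^{-iN\theta}\,d\theta.
\end{equation}
Bounding the integrand by \eqref{eq:decay} shows that
\begin{equation}\label{eq:sup}
\sup_N\hat B_Nx_n^N\le Ch_n.
\end{equation}
Next take $N=n$ in \eqref{eq:fejer} and substitute $\theta=y/\sigma_F(x_n)$. By \eqref{eq:decay}, dominated convergence applies, and the right side is asymptotic to $c_0F(x_n)/\sigma_F(x_n)$. Using both choices of $F$, we find
\begin{equation}\label{eq:average}
\sum_j\omega_j\hat B_{n+j}x_n^{n+j}=(1+o(1))h_n,\qquad\sum_j\omega_j\hat A_{n+j}x_n^{n+j}=(L+o(1))h_n.
\end{equation}

Now apply Lemma~\ref{le:smooth} with $x=x_n$, and recall that $\hat A_N=N^dA_N$ and $\hat B_N=N^dB_N$. Together with \eqref{eq:sup} this gives, for fixed $j$ and $\ell$,
\[
\limsup_{n\to\infty}h_n^{-1}\big|\hat A_{n+j+1}x_n^{n+j+1}-\hat A_{n+j}x_n^{n+j}\big|\le4C/\ell.
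\]
As $\ell$ is arbitrary, $\hat A_{n+j}x_n^{n+j}=\hat A_nx_n^n+o(h_n)$ for each fixed $j$. The same holds for $\hat B$. By \eqref{eq:sup} we may insert this termwise into \eqref{eq:average}, which yields
\begin{equation}\label{eq:final}
\hat B_nx_n^n=(1+o(1))h_n,\qquad\hat A_nx_n^n=(L+o(1))h_n.
\end{equation}
Thus $A_n/B_n\to L$. Since $v_1,\dots,v_p$ are distinct with probability tending to $1$, this proves Theorem~\ref{te:logic}.

For Theorem~\ref{te:count} take $p=0$, so that $B=\cG(x)$. In the wild case $d=0$ and $c_0=(2\pi)^{-1/2}$, and \eqref{eq:final} is the stated formula. In the tame case let $\alpha=\alpha_{\hat B}$ and $x_n=\rho e^{-t_n}$. Then $nt_n\to\alpha$ and $\sigma_{\hat B}(x_n)\sim n/\sqrt\alpha$. Hence \eqref{eq:final} and regular variation give
\[
|\cG_n|/n!\sim c\,\rho^{-n}n^{-d-1}\hat B(\rho e^{-1/n}).
\]
The last factor is regularly varying in $n$ by \eqref{eq:sector}.
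\end{proof}

\begin{proof}[Proof of Theorem~\ref{te:local}]
Let $\mu_n$ denote the empirical measure, and let $\mathcal E_1,\dots,\mathcal E_p\subset\fG$ be sets that depend on finitely many coordinates. Membership in each of them is a first-order property of the rooted graph. By Theorem~\ref{te:logic},
\[
\Ex\Big[\prod_{i=1}^p\mu_n(\mathcal E_i)\Big]=\Prob\big((\mG_n,v_i)\in\mathcal E_i\text{ for }1\le i\le p\big)
\]
converges. By the Stone--Weierstrass theorem, the functions $\mu\mapsto\prod_i\mu(\mathcal E_i)$ span a dense subspace of the continuous functions on the compact space of probability measures on $\fG$. So $\mu_n$ converges in distribution. Its mean, which is the law of $(\mG_n,v_1)$, therefore converges weakly.
\end{proof}

\end{document}
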